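# The competitive ratio of online Euclidean Steiner tree and forest, with and without predictions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1992 Alon and Azar showed that the competitive ratio of online Steiner tree in the Euclidean plane lies between $\Omega(\log k/\log\log k)$ and $O(\log k)$. We close this gap, including the leading constant: the ratio is $(2+o(1))\log k/\log\log k$. The same holds for Steiner forest, in every dimension $d\ge2$, with or without randomization. We also determine the order of the ratio in every Banach space, and the optimal dependence on the error when the requests are predicted in advance.

## 1. Introduction

Let $X$ be a real Banach space. A *network* is a finite collection of segments in $X$, and its cost is its total length. In *online Steiner forest*, $k$ pairs of distinct points (terminals) arrive one at a time. After each arrival the algorithm irrevocably buys segments so that their union connects every pair seen so far. As in [AA], a new segment may attach to any point of an old one. We write $\mathrm{OPT}$ for the infimum cost of a feasible network.

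In *online Steiner tree*, points $x_0,\dots,x_k$ arrive and must be spanned by a connected network. This is the case of the pairs $\{x_0,x_i\}$, since the purchase of a segment can be postponed until it is connected to $x_0$.

We write $|\cdot|$ for length and $\#$ for cardinality. Logarithms are to base 2. Put
$$\psi(k)=\frac{\log k}{\log\log k}\quad(k\ge16),\qquad \psi(k)=2\quad(k<16).$$

### Previous results

In general metrics the optimal ratio is $\Theta(\log k)$, by Imase and Waxman [IW] for trees and Berman and Coulston [BC] for forests. The greedy forest algorithm was recently shown to have ratio $\Theta(\log k\log\log k)$ [GHHJ].

In the plane, Alon and Azar [AA] proved a lower bound of $\Omega(\psi(k))$, also for randomized algorithms. Angelopoulos [An] matched it on a restricted class of instances whose optimal tree has a simple structure. To my knowledge, the best upper bound for general instances has remained $O(\log k)$, even for trees in the plane.

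Given a prediction of the requests with $\eta$ errors, Xu and Moseley [XM] and Azar, Panigrahi and Touitou [APT] obtained ratio $O(\log\eta)$. Jabal Ameli, Sanità and Venzin [JSV] showed that for any online covering problem a ratio $\rho(k)$ can be turned into $O(\rho(\eta))$, though not always in polynomial time. Finding the best guarantee with predictions thus amounts to finding the classical ratio. For Euclidean Steiner problems, this is the question left open by Alon and Azar.

### New results

**Theorem 1.** Online Steiner forest in Euclidean $\mathbb R^d$ has a deterministic polynomial-time algorithm with competitive ratio $(2+o(1))\psi(k)$. The algorithm does not know $k$, and the $o(1)$ term does not depend on $d$. For every $d\ge2$, every randomized algorithm has ratio at least $(2-o(1))\psi(k)$ against an oblivious adversary, even for Steiner tree with $k$ known.

Running time is measured in the usual real-number model with square roots.

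Let $\rho_X(k)$ be the optimal ratio in $X$ on inputs with at most $k$ requests. Recall that $X$ is *superreflexive* if and only if it has an equivalent uniformly convex norm [En].

**Theorem 2.** Let $\dim X\ge2$. The following hold for trees and for forests, and for deterministic and randomized algorithms.

| Space $X$ | $\rho_X(k)$ |
|---|---|
| any fixed finite-dimensional space, such as the rectilinear plane | $(2+o(1))\,\psi(k)$ |
| $\ell_p$, $1<p<\infty$ | $(\max\{p,2\}+o(1))\,\psi(k)$ |
| superreflexive | $\Theta(\psi(k))$ |
| not superreflexive | $\Theta(\log k)$ |

For predictions we use the error measure of [APT]. A predicted set of pairs has *error $(\eta,D)$* if some partial matching between actual and predicted pairs has total cost $D$ and leaves $\eta$ pairs unmatched on the two sides together. Matching two pairs costs the least total distance needed to move one onto the other. The case $D=0$ is the measure of [JSV].

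**Theorem 3.** Euclidean Steiner tree and forest with predictions have a deterministic polynomial-time algorithm of cost
$$O\big(\psi(\min\{k,\eta\})\big)\cdot\mathrm{OPT}+O(D),$$
simultaneously for all errors $(\eta,D)$ of the prediction. The constants are absolute, and the dependence on $\eta$ is optimal up to a constant factor.

### The idea

The classical algorithms pay $O(\mathrm{OPT})$ at each of about $\log k$ distance scales. We group the scales into windows of about $\frac12\log\log k$ scales. Within a window, we buy only those parts of an edge that are not already close to something bought.

Compare the optimal networks at the coarse and fine ends of a window. If their lengths are almost equal, uniform convexity forces nearly all edges of the window to run along a few long straight segments. We pay for those segments only once. The differences in length telescope over the windows.

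The intuition comes from Jones's traveling salesman theorem [Jo, Sc], which says that a short connected set is flat at most locations and scales. The proof is elementary and does not use that theorem.

## 2. The algorithm

Write $L=\mathrm{OPT}$. A set is *$r$-separated* if its points are pairwise at distance at least $r$.

### 2.1 Candidate edges

We first generate a solution of cost $O(L\log 2k)$ without buying it. This step is a net-based variant of [BC, Um].

For every $i\in\mathbb Z$ maintain a point set $V_i$ and an edge set $E_i$, both initially empty. On a request $\{x,y\}$, let $h=\lfloor\log\|x-y\|\rfloor$ and do the following.

1. For every $i\le h$, insert $x$ into $V_i$ if $\operatorname{dist}(x,V_i)\ge2^i$. Then let $x_i$ be the point of $V_i$ nearest to $x$, breaking ties by order of arrival. Do the same for $y$.
2. Offer the edges $x_ix_{i+1}$ and $y_iy_{i+1}$ to $E_i$ for every $i<h$, and offer $x_hy_h$ to $E_h$. The set $E_i$ accepts an edge if its endpoints are distinct and not yet connected in the graph $E_i$.

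We have $\|x-x_i\|<2^i$, and $x_i=x$ for all sufficiently negative $i$. Thus finitely many edges are accepted, and $\bigcup_iE_i$ connects every pair. Moreover:

- **(E1)** $V_i$ is $2^i$-separated. The graph $E_i$ is acyclic, its vertices lie in $V_i\cup V_{i+1}$, and its edges are shorter than $4\cdot2^i$.
- **(E2)** $\#V_i\le2L/2^i$ and $\#E_i\le\min\{3L/2^i,\,2k\}$. If $2^i>L$, then $E_i$ is empty.

For (E2), each point of $V_i$ has a partner at distance at least $2^i$. A feasible network therefore has length at least $2^{i-1}$ in each of the disjoint open balls of radius $2^{i-1}$ around these points. The bounds on $\#E_i$ follow from acyclicity. Summing gives
$$\sum_{i:\,2^i\le L/k}2^i\,\#E_i\le4L,\qquad \sum_i2^i\,\#E_i=O(L\log 2k).\tag{1}$$

We have $V_i=V_{i+1}$ unless some distance between terminals lies in $[2^i,2^{i+1})$. So only $O(k^2)$ scales need to be stored.

### 2.2 Thinning

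The next lemma is used once in the algorithm and once in the analysis.

**Lemma 4.** For $\sigma>0$ there is an online procedure $\mathrm{Thin}(\sigma)$ that receives segments one at a time. For each segment it buys some *pieces*, which are non-overlapping subsegments of it, and some *connectors*. After $n$ segments:

- (a) the endpoints of each input segment are connected by what has been bought;
- (b) there are at most $2n$ pieces and at most $2n$ connectors, and each connector has length at most $\sigma$;
- (c) pieces of different input segments are at distance at least $\sigma$.

*Proof.* Maintain a partition of the pieces into groups, each connected within the bought network. When $[u,v]$ arrives, define for each existing group $C$ the compact set
$$Z_C=\{z\in[u,v]:\ z\text{ is within distance }\sigma\text{ of a piece in }C\}.$$
Set $z=u$. While some unvisited group $C$ has $Z_C\cap[z,v]\ne\emptyset$, do the following.

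- Choose the unvisited group $C$ for which the first point $p$ of $Z_C\cap[z,v]$ is earliest. Let $p'$ be the last point of $Z_C$.
- Buy the piece $[z,p]$ if $z\ne p$. Buy connectors from $p$ and $p'$ to their nearest points on the pieces of $C$.
- Mark $C$ as visited and set $z=p'$.

Finally, buy the piece $[z,v]$ if $z\ne v$. Merge the new pieces and the visited groups into one group. This gives (a).

An interior point of a new piece lies in no $Z_C$. Indeed, the sets of visited groups lie behind it, and those of unvisited groups are avoided by the choice of $p$ or by the stopping rule. This gives (c).

A step that visits $m$ groups buys at most $m+1$ pieces and $2m$ connectors, and changes the number of groups by $1-m$. So the values of $m$ sum to at most $n$, which gives (b). ∎

In Euclidean space, each piece contributes at most one interval to $Z_C$, and it is found by solving quadratic equations. The procedure therefore runs in polynomial time.

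### 2.3 Windows

A *window of width $w\ge4$* is a set of scales $W=\{a,\dots,a+w-1\}$ with $a$ divisible by $w$. Each window has its own copy of $\mathrm{Thin}(2^a/w^2)$.

**The algorithm passes each edge accepted by $E_i$ to the copy of one window containing $i$, and buys what that copy buys.**

The choice of window is specified in Section 3.2. For any choice, the output is feasible by Lemma 4(a). By (E1) and Lemma 4(b) we also have a crude bound.

- **(T)** At any time, a copy has spent at most $6\sum 2^i$, where the sum has one term $2^i$ for each edge of $E_i$ it has received.

By (1), the algorithm is therefore $O(\log 2k)$-competitive in every normed space.

## 3. The upper bound

For $q\ge2$, call the norm *$q$-convex* if there is $c>0$ such that
$$\Big\|\frac{x+y}2\Big\|\le1-c\|x-y\|^q\quad\text{for all unit vectors }x,y.$$
Euclidean norms are 2-convex with $c=1/8$. In Sections 3.1 and 3.2 the norm is $q$-convex, and implicit constants depend only on $q$ and $c$.

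### 3.1 The cost of one window

The *chord* of a path is the segment joining its endpoints.

**Lemma 5.** Let $P$ be a path of length at most $R$ with chord $s$. If a point of $P$ is at distance more than $\tau$ from $s$, then $|P|-|s|\ge2c\,\tau^q/R^{q-1}$.

*Proof.* Let $s=[u,v]$ and let $z$ be the point. Write $z-u=\alpha x$ and $v-z=\beta y$ with unit vectors $x,y$. By symmetry assume $0<\alpha\le\beta$. Comparing $z$ with $u+\frac{\alpha}{\alpha+\beta}(v-u)\in s$ gives
$$\tau<\frac{\alpha\beta}{\alpha+\beta}\|x-y\|\le\alpha\|x-y\|.$$
Hence
$$|s|\le\alpha\|x+y\|+\beta-\alpha\le\alpha+\beta-2c\alpha\|x-y\|^q\le|P|-2c\,\tau^q/\alpha^{q-1},$$
and $\alpha\le R$. ∎

We also use a packing fact.

- **(P)** At most $1+2|P|/r$ points of an $r$-separated set lie within distance $r/4$ of a path $P$.

This holds because their nearest points on $P$ are $r/2$-separated.

Fix the whole input. Let $\mathcal R_a$ be the set of requests that inserted a point into some $V_i$ with $i\ge a$, and let $f(a)$ be the optimum for $\mathcal R_a$. Then $f$ is nonincreasing and $0\le f\le L$. By (E2), $\#\mathcal R_a\le4L/2^a$.

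**Proposition 6.** Let $W=\{a,\dots,a+w-1\}$ be a window. Whichever edges of $\bigcup_{i\in W}E_i$ it receives, its copy spends at most
$$\big(1+O(1/w)\big)L+O\big(w^{4q+1}2^{qw}\big)\big(f(a)-f(a+2w)\big).$$

*Proof.* Set
$$\sigma=\frac{2^a}{w^2},\qquad\tau=\frac{\sigma}{10},\qquad\lambda=5\cdot2^{a+w},\qquad R=w^22^{a+w}.$$
Then $R\le2^{a+2w}$ and $R/\tau=10w^42^w$.

Let $F$ be a feasible network for $\mathcal R_a$ with $|F|\le2L$. After subdividing at intersections and deleting redundant segments, we may assume that $F$ is an embedded forest. Put
$$\Delta=|F|-f(a+2w),\qquad\Gamma=(R/\tau)^q\Delta+L/w^2.$$
We show that the copy spends at most $|F|+O(w\Gamma)$. Letting $|F|\to f(a)$ then proves the proposition.

**Step 1: straighten the coarse part of $F$.** Let $F_0$ be the union of the paths in $F$ that join the pairs of $\mathcal R_{a+2w}$. These pairs have at most $8L/R$ terminals, and every leaf of $F_0$ is one of them.

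Cut $F_0$ at these terminals and at its branch points. Cut further so that each part has length at most $R$. This yields paths $P_1,\dots,P_n$ with $n\le18L/R$. In particular,
$$n\lambda=O(L/w^2).$$
Their chords $s_1,\dots,s_n$ form a feasible network for $\mathcal R_{a+2w}$. Therefore
$$|F\setminus F_0|+\sum_m\big(|P_m|-|s_m|\big)\le\Delta.\tag{2}$$

Call $P_m$ *bent* if it has a point at distance more than $\tau$ from $s_m$. By (2) and Lemma 5, there are $O(\Delta R^{q-1}/\tau^q)$ bent paths.

**Step 2: separate the chords.** For the analysis only, run $\mathrm{Thin}(\lambda)$ on $s_1,\dots,s_n$. Let $A$ be the union of the resulting pieces. Together with the connectors, they are feasible for $\mathcal R_{a+2w}$. So $|A|+2n\lambda\ge f(a+2w)$.

Removing these pieces from their chords leaves at most $3n$ intervals, which we call *gaps*. The gaps have total length
$$\sum_m|s_m|-|A|\le\Delta+2n\lambda.\tag{3}$$

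**Step 3: few vertices are far from $A$.** Call a point *regular* if it is within distance $2\tau$ of $A$. Fix $i\in W$ and put $r=2^i$. We claim that $V_i\cup V_{i+1}$ contains $O(\Gamma/r)$ irregular points.

Let $V$ be either of the two sets. It is $r$-separated, and $F$ connects each of its points to a partner at distance at least $r$. Note that $2\tau\le r/4$ and $r\le\min\{\lambda,R\}$. Every irregular $x\in V$ is of one of three kinds.

- *The distance from $x$ to $F_0$ exceeds $\tau$.* Then $F\setminus F_0$ has length at least $\tau$ in the ball of radius $\tau$ around $x$. These balls are disjoint, so by (2) there are at most $\Delta/\tau$ such points.
- *The point $x$ is within $\tau$ of a bent path.* By (P), each bent path accounts for at most $3R/r$ points. The total is $O((R/\tau)^q\Delta/r)$.
- *The point $x$ is within $\tau$ of a path $P_m$ that is not bent.* Then it is within $2\tau$ of $s_m$. Being irregular, it is within $2\tau$ of a gap. By (P) and (3), there are at most $3n+2(\Delta+2n\lambda)/r$ such points.

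Each of the three counts is $O(\Gamma/r)$, proving the claim.

**Step 4: few edges have an irregular endpoint.** Assign to each regular point a nearest point of $A$. Since $8r+4\tau<\lambda$, Lemma 4(c) implies:

- $(*)$ Regular points that are pairwise within distance $8r$ are all assigned to points of one chord.

Call an edge of $E_i$ *good* if both its endpoints are regular, and *bad* otherwise.

The neighbours of any vertex in $E_i$ are pairwise within distance $8r$. By $(*)$, its regular neighbours lie within $2\tau$ of a single segment of length at most $9r$. Applying (P) to $V_i$ and $V_{i+1}$, it has at most 38 regular neighbours.

Since $E_i$ is acyclic, the number of edges with two irregular endpoints is at most the number of irregular vertices. By Step 3, $E_i$ therefore has $O(\Gamma/r)$ bad edges, each shorter than $4r$.

Summing over $i\in W$, the bad edges have total length $O(w\Gamma)$. This also bounds the pieces that the algorithm buys from them.

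**Step 5: good edges pay for each chord only once.** By $(*)$, both endpoints of a good edge are within $2\tau$ of one chord. By convexity, so is the entire edge. Assign the edge to that chord.

Fix a chord $s=[u,v]$ and a linear functional $\phi$ of norm one with $\phi(v-u)=|s|$. Then $\phi$ is an isometry on $s$. For points $z,z'$ within $2\tau$ of $s$, it follows that
$$\|z-z'\|\le|\phi(z)-\phi(z')|+8\tau.\tag{4}$$

Consider the pieces that the algorithm buys from edges assigned to $s$. Pieces of different edges are at distance at least $\sigma=10\tau$, so by (4) their images under $\phi$ are disjoint. Pieces of the same edge have non-overlapping images, because $\phi$ is linear. All the images lie in an interval of length $|s|+4\tau$. By (4) again, each piece is at most $8\tau$ longer than its image.

By (E2), the window receives $N\le6L/2^a$ edges. So the pieces of good edges, together with all connectors, cost at most
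$$\sum_m\big(|s_m|+4\tau\big)+2N\cdot8\tau+2N\sigma\le|F|+O(L/w^2).$$
Adding the bound of Step 4 gives $|F|+O(w\Gamma)$. ∎

### 3.2 Summing over windows

**Theorem 7.** For a $q$-convex norm, the windows can be chosen deterministically and without knowing $k$ so that the algorithm is $(q+o(1))\psi(k)$-competitive.

*Proof.* Call a window *relevant* if it meets $\{i:L/k<2^i\le L\}$. This is an interval of at most $\log k+1$ integers. By (T), (E2) and (1), all other windows together cost $O(L)$.

For a fixed width $w$, monotonicity of $f$ gives
$$\sum_{j\in\mathbb Z}\big(f(jw)-f((j+2)w)\big)\le2L.\tag{5}$$

*Known $k$.* Let $u=\log\log k$, and use only windows of width $w=\lfloor(u-\sqrt u)/q\rfloor$. At most $(q+o(1))\psi(k)$ of them are relevant. By Proposition 6 and (5), the ratio is at most
$$(q+o(1))\psi(k)+O\big(u^{4q+1}2^{-\sqrt u}\log k\big)=(q+o(1))\psi(k).\tag{6}$$

*Unknown $k$.* To preserve the leading constant, we widen the windows gradually. Put $w_m=\max\{4,\lfloor(m^2-m)/q\rfloor\}$.

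For an integer $v\ge1$, write $v=m^2+y$ with $0\le y\le2m$, and define a partition $\mathcal P_v$ of $\mathbb Z$ into windows as follows. Divide $\mathbb Z$ into the blocks $[b\,w_{m-1}w_m,\,(b+1)w_{m-1}w_m)$ for $b\in\mathbb Z$. Cut block $b$ into windows of width $w_m$ if $(b\bmod m)<y$, and into windows of width $w_{m-1}$ otherwise.

Passing from $\mathcal P_v$ to $\mathcal P_{v+1}$ recuts at most one residue class of blocks modulo $m$. Nothing changes when $v+1$ is a square. The edges created by the $t$-th request use the partition $\mathcal P_{v(t)}$, where $v(t)=\lfloor\log\log(t+3)\rfloor$.

Let $u=v(k)$ be large and put $h=\lceil2\log u\rceil$. Apply (T) and (1) to the prefix of requests with $v(t)<u-h$. Its cost is $O(2^{u-h}L)=O(L\log k/u^2)$. This accounts for every window that is not used afterwards.

The remaining windows belong to $\mathcal P_{u-h},\dots,\mathcal P_u$. They have at most three different widths, each equal to $(1+o(1))u/q$ and at most $(u-\sqrt u)/q$.

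The partition $\mathcal P_{u-h}$ has at most $(q+o(1))\psi(k)$ relevant windows. Each of the next $h$ steps has $m=\Theta(\sqrt u)$, and so creates $O(\psi(k)/\sqrt u+u)$ more. The total is still $(q+o(1))\psi(k)$. Proposition 6, with (5) applied to each of the widths, gives (6) again. ∎

### 3.3 The upper bounds in Theorems 1 and 2

The upper bound in Theorem 1 is the case $q=2$, $c=1/8$ of Theorem 7.

The space $\ell_p$ is $\max\{p,2\}$-convex for $1<p<\infty$ [Ha]. By Pisier's theorem [Pi], every superreflexive space has an equivalent $q$-convex norm for some finite $q$. Running the algorithm in that norm loses only a constant factor. The general $O(\log k)$ bound was shown in Section 2.3.

If $X$ is finite-dimensional, choose a Euclidean norm $\|\cdot\|_2\le\|\cdot\|$ and put $\|x\|_*^2=\|x\|^2+\varepsilon\|x\|_2^2$. For $\|x\|_*=\|y\|_*=1$, convexity and the parallelogram law give
$$\|(x+y)/2\|_*^2\le1-\varepsilon\|x-y\|_2^2/4.$$
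All norms on $X$ are equivalent, so $\|\cdot\|_*$ is 2-convex. It is within a factor $\sqrt{1+\varepsilon}$ of $\|\cdot\|$. Hence $\limsup_k\rho_X(k)/\psi(k)\le2\sqrt{1+\varepsilon}$ for every $\varepsilon>0$.

## 4. Lower bounds

All the lower bounds are for Steiner tree. As in [IW, AA], the adversary reveals a random curve at increasing resolution.

Fix a unit vector $e$ and a functional $\phi$ of norm one with $\phi(e)=1$, and let $H=\ker\phi$. Fix $0<\varepsilon\le1/10$ and an even integer $M\ge4/\varepsilon$. Put $a_j=M^{-j}$. A *$j$-cell* is an interval $[ia_j,(i+1)a_j]\subseteq[0,1]$ with $i$ an integer.

Define random maps $g_j:[0,1]\to H$, starting from $g_0=0$. For each $j$-cell $J$, choose a random vector $v_J\in H$ with $\|v_J\|\le1$, and set
$$g_{j+1}(x)=g_j(x)+\operatorname{dist}(x,a_j\mathbb Z)\,v_J\qquad(x\in J).$$
Let $\gamma_j(x)=xe+g_j(x)$. In round $j=0,\dots,t$, reveal those points $\gamma_j(ia_j)$ that have not yet appeared. The map $g_{t+1}$ is used only in the analysis.

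There are $M^t$ requests besides the root $0$. Later rounds do not move revealed points, so all terminals lie on $\gamma_t$ and
$$\mathrm{OPT}\le1+\int_0^1\|g_t'(x)\|\,dx.\tag{7}$$
Let $\mu_j$ be the measure of $\{x:\|g_j'(x)\|\le1\}$.

**Lemma 8.** Suppose that, conditionally on $g_0,\dots,g_j$, the vector $v_J$ of each $j$-cell lies in any given ball of radius $1/(\varepsilon^2M)$ with probability at most $\beta$. Then every deterministic algorithm has expected cost at least
$$(1-\beta)(1-7\varepsilon)\sum_{j=1}^t\mathbb E\,\mu_j.$$

*Proof.* Let $G_j$ be the union of the segments bought by the end of round $j$. For a point $P$ with $\phi(P)\in[0,1]$, define its *offset* $z_j(P)=P-\gamma_j(\phi(P))$. Among such points, put
$$T_j=\{P:\|z_j(P)\|\le a_j/\varepsilon\},$$
$$U_j=\{P\in T_j:\ \|z_j(P)\|\ge a_j\ \text{ or }\ \operatorname{dist}(\phi(P),a_j\mathbb Z)\ge\varepsilon a_j\}.$$
If $P\in T_{j+1}$, then
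$$\|z_j(P)\|\le a_j/2+a_{j+1}/\varepsilon<a_j.\tag{8}$$
In particular, the tubes $T_j$ are nested.

*Claim 1: $|G_j\cap U_j|\ge(1-7\varepsilon)\mu_j$ for $j\ge1$.*

Let $I$ be one half of a $(j-1)$-cell. It consists of $N=M/2$ $j$-cells, and $g_j$ is affine on it. Suppose $\|g_j'\|\le1$ on $I$. Let $\ell$ be the length of $G_j\cap U_j\cap\phi^{-1}(\operatorname{int}I)$. It suffices to prove $\ell\ge(1-7\varepsilon)|I|$.

Call a $j$-cell in $I$ *cut* if it has an interior point $x$ with $G_j\cap T_j\cap\phi^{-1}(x)=\emptyset$. Choose one such witness $x$ in each cut cell, and let $b$ be the number of cut cells.

The image $\phi(G_j\cap U_j)$ contains the middle $1-2\varepsilon$ fraction of every uncut cell. Since $\phi$ is 1-Lipschitz,
$$\ell\ge(N-b)(1-2\varepsilon)a_j.$$

Between the hyperplanes $\phi^{-1}(x)$ of two consecutive witnesses lies a terminal of offset zero. Its path to the root cannot reach either hyperplane while it is in $T_j$. So, strictly between the hyperplanes, $\|z_j\|$ takes every value in $[a_j,a_j/\varepsilon]$ on $G_j$.

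The map $z_j$ is 3-Lipschitz on $\phi^{-1}(I)$. Thus this slab contributes at least $(1/\varepsilon-1)a_j/3\ge a_j/(4\varepsilon)$ to $\ell$, and
$$\ell\ge(b-1)\,a_j/(4\varepsilon).$$

If $b-1\ge4\varepsilon N$, the second bound gives $\ell\ge|I|$. Otherwise $b\le5\varepsilon N$, because $\varepsilon N\ge2$, and the first bound gives $\ell\ge(1-7\varepsilon)|I|$.

*Claim 2: conditionally on $g_0,\dots,g_j$, each $P\in U_j$ lies in $T_{j+1}$ with probability at most $\beta$.*

If $\|z_j(P)\|\ge a_j$, the probability is zero by (8). Otherwise $\delta=\operatorname{dist}(\phi(P),a_j\mathbb Z)\ge\varepsilon a_j$. Let $J$ be the $j$-cell containing $\phi(P)$. Then $P\in T_{j+1}$ means
$$\|z_j(P)-\delta v_J\|\le a_j/(\varepsilon M).$$
This puts $v_J$ within $1/(\varepsilon^2M)$ of $z_j(P)/\delta$, proving the claim.

The conditioning determines $G_j$ and $U_j$. By the two claims and Fubini's theorem,
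$$\mathbb E\,|G_j\cap(T_j\setminus T_{j+1})|\ge(1-\beta)(1-7\varepsilon)\,\mathbb E\mu_j.$$
The sets $T_j\setminus T_{j+1}$ are disjoint and $G_j\subseteq G_t$. Summing over $j$ proves the lemma. ∎

By averaging over random bits, the lemma also holds for randomized algorithms. In each application below, $\mathrm{OPT}$ has a deterministic upper bound, so we obtain a lower bound on the competitive ratio.

**The constant 2 in every space with $\dim X\ge2$.** Let $q=2$. Let $M$ be the least even integer that is at least $\varepsilon^{-4}t^{1/q}$, and put $\theta=1/(\varepsilon^3M)$. Then $t\theta^q\le\varepsilon^q$.

Fix a unit vector $v\in H$. Take $v_J=\theta\xi_jv$ for all $j$-cells $J$, where the $\xi_j$ are independent and uniform on $[-1,1]$. The balls in Lemma 8 have radius $\varepsilon\theta$, so we may take $\beta=\varepsilon$.

Let $r_i(x)$ be $+1$ on the left half and $-1$ on the right half of each $i$-cell. These functions are orthonormal, because $M$ is even. Since $g_j'=\theta v\sum_{i<j}\xi_ir_i$, for every $j\le t$ we have
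$$\int_0^1\|g_j'\|^2\le t\theta^2\le\varepsilon^2.$$
Hence $\mu_j\ge1-\varepsilon^2$, and $\mathrm{OPT}\le1+\varepsilon$ by (7). The ratio is at least $(1-O(\varepsilon))t$.

The number of requests satisfies $\log(M^t)=\frac tq\log t+O_\varepsilon(t)$. For large $k$ we may therefore take $t=\lfloor(q-\varepsilon)\psi(k)\rfloor$. Letting $\varepsilon\to0$ gives the lower bound $(2-o(1))\psi(k)$.

**The constant $p$ in $\ell_p$, for $p>2$.** Use the same parameters with $q=p$. Let $e_0,e_1,\dots$ be the standard basis. Take $e=e_0$, let $\phi$ be the corresponding coordinate, and set $v_J=\theta\xi_je_{j+1}$ for all $j$-cells. Then $\|g_j'\|^p\le t\theta^p\le\varepsilon^p$ for $j\le t$. So $\mu_j=1$ and $\mathrm{OPT}\le1+\varepsilon$. The same calculation gives $(p-o(1))\psi(k)$.

**Spaces that are not superreflexive.** If $X\cong H\oplus\mathbb R$ is not superreflexive, neither is $H$. By the theorem of James and Enflo [Ja, En], there is then $\delta\in(0,2]$ with the following property. For every $n$, the unit ball of $H$ contains vectors $y_\omega$, indexed by the binary strings of length at most $n$, such that
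$$y_\omega=\tfrac12(y_{\omega0}+y_{\omega1}),\qquad\|y_{\omega0}-y_{\omega1}\|\ge\delta$$
whenever $\omega$ is shorter than $n$. (A related link between superreflexivity and diamond graphs appears in [JS].)

Take $n=t+1$. Inductively, each $j$-cell $J$ carries a string $\omega$ of length $j$ such that $g_j'=(y_\omega-y_\emptyset)/2$ on $J$. Choose $v_J=\pm(y_{\omega0}-y_{\omega1})/4$ with a fair random sign. The two halves of $J$ then have the slopes belonging to $\omega0$ and $\omega1$, in some order, and their cells inherit these strings.

All slopes have norm at most 1, so $\mu_j=1$ and $\mathrm{OPT}\le2$. The two possible values of $v_J$ are at least $\delta/2$ apart. With $\varepsilon=1/10$ and a fixed even $M>400/\delta$, Lemma 8 applies with $\beta=1/2$. The ratio is $\Omega(t)=\Omega(\log k)$.

This completes the proofs of Theorems 1 and 2. ∎

## 5. Predictions

As in [APT, JSV], we buy partial solutions for the prediction under increasing budgets. The reduction of [APT] needs a *subset-competitive* online algorithm. That of [JSV] does not handle $D>0$, and is not shown to run in polynomial time for forests. We give a reduction that uses Theorem 1 as a black box.

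We use one offline result [GW]: given a feasible solution of the cut relaxation of Steiner forest, one can find in polynomial time a feasible forest of at most twice its cost. Also, replacing each component of a network by a minimum spanning tree on its terminals at most doubles the length. In particular, $\mathrm{OPT}$ can be approximated within a constant factor.

**Lemma 9.** Suppose each request $x$ arrives with a penalty $\pi(x)\in[0,\infty]$, which may be paid instead of serving it. There is a deterministic polynomial-time online algorithm whose total payment is
$$O\Big(\psi(\#Q)\cdot\mathrm{OPT}+\sum_{x\notin Q}\pi(x)\Big)$$
for every set $Q$ of requests. Here $\mathrm{OPT}$ is the optimum for serving all requests.

*Proof.* Maintain a nondecreasing power of two $\Lambda$ that is at least, and at most a constant times, the optimum for the requests so far, including the current one. An *epoch* is a maximal run of requests with the same $\Lambda$.

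Each epoch consists of stages $j=1,2,\dots$. Put $m_j=2^{j2^j}$, so that $\psi(m_j)=\Theta(2^j)$, and put $\theta_j=2^j\Lambda/m_j$. Stage $j$ starts a fresh copy of the algorithm of Theorem 1. It pays the penalty of $x$ if $\pi(x)\le\theta_j$, and otherwise forwards $x$ to the copy. The next stage begins once the sum of $\min\{\pi(x),\theta_j\}$ over the current stage exceeds $2^{j+1}\Lambda$.

Stage $j$ forwards at most $2m_j+1$ requests and pays at most $3\cdot2^j\Lambda$ in penalties. So it costs $O(2^j\Lambda)$.

Let $\Pi$ be the total penalty of the epoch's requests outside $Q$. If $m_j\ge\#Q$ and $2^j\Lambda\ge\Pi$, the sum never exceeds $2^{j+1}\Lambda$, and no later stage begins. The epoch therefore costs $O(\psi(\#Q)\Lambda+\Pi)$. The values of $\Lambda$ grow geometrically, so summing over epochs proves the lemma. ∎

*Proof of Theorem 3.* For a budget $B$, solve the following linear program on the complete graph of the predicted terminals:
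$$\min\sum_p z_p\quad\text{subject to}\quad\sum_e|e|\,y_e\le B,\qquad z_p+\sum_{e\in\delta(S)}y_e\ge1,\qquad y,z\ge0.$$
Here $p$ ranges over the predicted pairs, and $\delta(S)$ over the cuts separating $p$. (Rounding the lengths beforehand changes only the constants.)

The vector $2y$ is feasible for the cut relaxation of the pairs with $z_p\le1/2$. We thus obtain a forest $F_B$ of cost at most $4B$ that serves all but $2\sum_pz_p$ predicted pairs.

Fix a matching that witnesses error $(\eta,D)$. The matched predicted pairs have optimum at most $\mathrm{OPT}+D$. So if $B\ge2(\mathrm{OPT}+D)$, the program has value at most $\eta$, and $F_B$ misses at most $2\eta$ predicted pairs.

The algorithm runs in phases. The first budget is the distance between the points of the first request. In a phase with budget $B$, buy $F_B$ and start a fresh copy of the algorithm of Lemma 9. The penalty of a request is its least matching cost to a predicted pair served by $F_B$, or $\infty$ if there is none. Paying the penalty means buying the two matching segments, which does serve the request.

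If a request $\{x,y\}$ would bring the copy's payment above $B$, make no purchase for it in this phase. Instead, pass it to a new phase with budget $\max\{2B,\|x-y\|\}$. Each phase costs at most $5B$. A fresh copy spends $O(\|x-y\|)$ on its first request $\{x,y\}$, so each request opens $O(1)$ phases and the running time is polynomial.

Consider a phase with $B\ge2(\mathrm{OPT}+D)$. Let $Q$ consist of the requests that are unmatched, or matched to a pair missed by $F_B$. Then $\#Q\le\min\{k,3\eta\}$, and the other requests have total penalty at most $D$. By Lemma 9, the phase never ends if
$$B\ge B^*:=C\big(\psi(\min\{k,\eta\})\,\mathrm{OPT}+D\big),$$
where $C\ge2$ is a suitable absolute constant. Since $\|x-y\|\le\mathrm{OPT}$ for every request, the last budget is at most $2B^*$. Budgets at least double, so the total cost is $O(B^*)$.

For optimality, the empty prediction has error $(k,0)$, and the lower bound of Theorem 1 applies. ∎
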